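\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bt}{\mathbf t}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\hd}{\mathbin{\nabla}}

\begin{document}

\title[Domino tilings and complementary series]{Domino tilings and complementary series\\
for $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
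Let $G$ be a symplectic or split odd special orthogonal group over a $p$-adic field.
The unitarity problem for $G$ reduces to representations $\tau \rtimes \pi_0$, where the
exponents of $\pi_0$ lie in $\frac12 \Z$ and those of $\tau$ do not. We determine all
$\tau$ that occur in unitary representations: their classes in the Grothendieck ring of
the general linear groups are generating functions of domino tilings.

For $\pi_0$ of Arthur type we show that the unitarity of $\tau \rtimes \pi_0$ is then
equivalent to two explicit parity rules. This classifies all such complementary series,
in every rank and with no bound on the exponents.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ and let $G_n$ be $\mathrm{Sp}_{2n}(F)$
or the split group $\mathrm{SO}_{2n+1}(F)$. This paper is about the continuous families
in the unitary dual of $G_n$.

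The classification of unitary representations is one of the main reasons to compute Hecke
algebras of Bernstein blocks, see \cite{Ciu}. For inner forms of $\GL_n$ and
$\mathrm{SL}_n$ these algebras are built from affine Hecke algebras of type $A$
\cite{ABPS}. In that case the answer follows the pattern found by Tadi\'c \cite{Tad1}:
all is obtained from Speh representations, twisted by exponents smaller than $1/2$.
For $G_n$ there are complementary series with arbitrarily large exponents, and no general
pattern was known. We will find one, by an analysis which takes place almost entirely
in type $A$.

Let us describe the result. We write $\nu = |\det|$. A \emph{shape} is a triple
$k = (\rho,a,b)$, with $\rho$ a self-dual irreducible supercuspidal representation of a
general linear group and $a,b \geq 1$. It determines a unitary Speh representation $u_k$.
A \emph{line} is a pair $\ell = (\rho,x)$ with $0 < x < 1/2$. By standard reductions it
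suffices to consider the irreducible representations
\begin{equation}\label{eq:pi}
\pi = \Big( \prod\nolimits_\ell \tau_\ell \Big) \rtimes \pi_0 ,
\end{equation}
where $\tau_\ell$ has cuspidal support in $\rho \nu^{x + \Z}$ and all exponents of $\pi_0$
lie in $\frac12 \Z$.

Every Speh representation $u_k$ has exactly one twist on the line $(\rho,x)$ with exponent
between $-1/2$ and $1/2$:
\[
X_{k,x} = \begin{cases} u_k \nu^{x} & \text{if $a+b$ is even,}\\
u_k \nu^{x - 1/2} & \text{if $a+b$ is odd.} \end{cases}
\]
Let $e(k,x)$ be the absolute value of that exponent. We fix the line and regard
$k$ as the point $(a,b)$ of $\Z^2$. A finite set $\Gamma$ of such points defines a board,
glued from the $2 \times 2$ blocks centred at the points of $\Gamma$. A flip rotates two
dominoes which fill one of these blocks. For a domino tiling $t$ of the board, let $t(k)$
be the number of dominoes which have $k$ as the midpoint of a long side. To a class $C$ of
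tilings under flips we attach
\begin{equation}\label{eq:Z}
\sum\nolimits_{t \in C} \; \prod\nolimits_k X_{k,x}^{\, m_{k,x}(t)}, \qquad
m_{k,x}(t) = n_k - t(k) .
\end{equation}
Here $n_k = 1$ on $\Gamma$, while outside $\Gamma$ the $n_k$ are any integers, almost all
zero, for which the exponents are nonnegative. Precise definitions are given in Subsection
\ref{par:tilings}.

\begin{thmintro}\label{thm:1}
\textup{[see Theorems \ref{thm:irr} and \ref{thm:red}.]} \\
The expression \eqref{eq:Z} is the class of an irreducible representation, which we call
a domino representation. If the representation \eqref{eq:pi} is unitary, then every
$\tau_\ell$ is a domino representation.
\end{thmintro}

This involves no hypothesis on $\pi_0$, and every domino representation occurs, see Example
\ref{ex:all}. Atobe and M\'inguez \cite{AtMi} proved that a representation of good parity
is unitary if and only if it is of Arthur type. Over these representations we determine the
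complementary series completely.

\begin{thmintro}\label{thm:2}
\textup{[see Theorem \ref{thm:main}.]} \\
Let $\pi_0$ be unitary and of good parity. The representation \eqref{eq:pi} is unitary if
and only if every $\tau_\ell$ is a domino representation, with underlying set $\Gamma_\ell$
say, and the following hold for every choice of one tiling on each line.
\begin{itemize}
\item[(V)] If $u_k \rtimes \pi_0$ is reducible, then $\sum_x m_{k,x}$ is even.
\item[(E)] If $k \in \Gamma_{(\rho,x)}$, then the sum of the $m_{k,x'}$ with
$e(k,x') > e(k,x)$ is odd when $u_k \nu^{1/2} \rtimes \pi_0$ is reducible, and even otherwise.
\end{itemize}
\end{thmintro}

The reducibility questions in (V) and (E) can be decided with \cite{Ato}, and there is no
need to list all tilings (Remark \ref{rem:local}). A small deformation extends Theorem
\ref{thm:2} to every $\pi_0$ of Arthur type (Corollary \ref{cor:bad}). In particular it
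decides the unitarity of every Langlands quotient of
$\delta_1 \nu^{s_1} \times \cdots \times \delta_r \nu^{s_r} \rtimes \pi_{\mathrm{temp}}$
with all $s_i \notin \frac12 \Z$.

Let us compare this with earlier work. The case where all $\Gamma_\ell$ are empty is due to
Atobe--M\'inguez \cite{AtMi} and Hazeltine--Jiang--Liu--Lo--Zhang \cite{HJLLZ2}, and we use
it. The generic \cite{LMT} and the unramified \cite{Bar,MuTa} unitary duals only involve
sets $\Gamma_\ell$ of isolated points. For those (E) becomes Barbasch's interlacing
condition. Without such restrictions the problem had been treated in corank at most three
\cite{Tad4} and in corank four \cite{LLW}. A conjectural recursive description of the
unitary dual was proposed in \cite{HJLLZ1}.

We do not obtain the entire unitary dual. For arbitrary $\pi_0$, Theorem \ref{thm:red}
reduces the unitarity of $\pi$ to that of finitely many representations induced from
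$\pi_0$ and Speh representations with exponents smaller than $1$. We do not decide those
when the good parity part of $\pi_0$ is not unitary, or when $\pi_0$ is not irreducibly
induced from its good parity part.

\medskip

The proof consists of three steps.
\begin{itemize}
\item In Section \ref{sec:Laurent} we expand irreducible representations as Laurent
polynomials in the $X_{k,x}$. These variables form a cluster of the kind studied by
Hernandez--Leclerc \cite{HeLe}. The positivity of the expansion and the existence of extreme
terms follow Kashiwara--Kim \cite{KaKi}.
\item In Section \ref{sec:domino} we show that the irreducible representations whose
expansion has only simple poles are precisely the domino representations. The appearance of
tilings in the expansions of twisted Speh representations is known from the octahedron
recurrence \cite{Spe}.
\item In Section \ref{sec:unit} we multiply $\pi$ with large complementary series of general
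linear groups, as Tadi\'c did in \cite{Tad1}. This splits $\pi$ into the terms of its Laurent
expansion. A double pole destroys unitarity, while a simple pole allows us to compare the
signs of the Hermitian form on two terms.
\end{itemize}

\section{Notations and conventions}
\label{sec:not}

All representations are smooth, complex and of finite length. We denote normalized parabolic
induction by $\times$ for general linear groups and by $\rtimes$ for the groups $G_n$. The
Grothendieck groups of the general linear groups form a polynomial ring $R$, with one
variable for each segment. We often identify a representation with its class. The
Grothendieck groups of the $G_n$ form an $R$-module, on which $\sigma$ and its contragredient
$\sigma^\vee$ act in the same way.

We label the irreducible elements of $R$ by their Langlands multisegments. If a product of two
of them is irreducible, then its multisegment is the sum of the two multisegments.

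Let $\delta$ be the square-integrable representation built from $a$ twists of $\rho$. Then
$u_k = u(\rho,a,b)$ is the Langlands quotient of
$\delta \nu^{(b-1)/2} \times \cdots \times \delta \nu^{(1-b)/2}$. We put $u(\rho,a,b) = 1$ if
$ab = 0$. The following facts are from \cite{Tad1,Tad3,LaMi}. All exponents are real.
\begin{itemize}
\item[(S1)] Every $u_k \nu^s$ is a prime element of $R$. A product of such representations is
irreducible if the product of any two of its factors is. The product
$u(\rho,a,b)\nu^s \times u(\rho',a',b')\nu^{s'}$ is reducible if and only if $\rho \cong \rho'$,
\[
|s-s'| - \tfrac{|a-a'| + |b-b'|}{2} \in \Z_{>0} \quad \text{and} \quad
|s-s'| \leq \tfrac{a+a'+b+b'}{2} - 1 .
\]
\item[(S2)] In $R$ we have
\[
u_k \nu^{1/2} \times u_k \nu^{-1/2} =
u(\rho,a+1,b) \, u(\rho,a-1,b) + u(\rho,a,b+1) \, u(\rho,a,b-1) .
\]
\item[(S3)] The representation $u_k \nu^s \times u_k \nu^{-s}$ is unitary for $|s| < 1/2$, and
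is not unitary for $1/2 < s < 1$.
\end{itemize}

Let $\pi$ be an irreducible $G_n$-representation with cuspidal support
$\rho_1 \nu^{s_1} \otimes \cdots \otimes \rho_r \nu^{s_r} \otimes \sigma$, where the $\rho_i$
are unitary. It is \emph{weakly real} if all $\rho_i$ are self-dual. Every irreducible unitary
representation is irreducibly induced from a unitary representation of a general linear group
and a weakly real unitary representation \cite{Tad2}. Therefore we only consider weakly real
representations.

We call $\pi$ \emph{half-integral} if moreover all $s_i$ lie in $\frac12 \Z$. For
$s \in \frac12 \Z$ one says that $\rho \nu^s$ has \emph{good parity} if the parameter
$\rho \boxtimes S_{2|s|+1}$ has the same type (orthogonal or symplectic) as the dual group
of $G_n$, and \emph{bad parity} otherwise. A half-integral $\pi$ has good parity if all
$\rho_i \nu^{s_i}$ do.

For a line $\ell = (\rho,x)$ let $\Irr_\ell$ be the set of irreducible representations of
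general linear groups with cuspidal support in $\rho \nu^{x+\Z}$. Its span $R_\ell$ is a
polynomial subring of $R$. Since cuspidal reducibility points lie in $\frac12 \Z$ \cite{Moe2},
the Jantzen decomposition \cite{Jan} takes the following form.

\begin{prop}\label{prop:Jantzen}
Let $\pi_0$ be irreducible and half-integral and let $\tau_\ell \in \Irr_\ell$, with
$\tau_\ell = 1$ for almost all $\ell$. Then \eqref{eq:pi} is irreducible. Every weakly real
irreducible representation has this form, for unique $\pi_0$ and $\tau_\ell$.
\end{prop}

The Hermitian dual of $\tau_\ell$ is $\tau_\ell^\vee$. Hence \eqref{eq:pi} is Hermitian if and
only if $\pi_0$ is. We use three standard principles, see for instance \cite{MuTa}.
\begin{itemize}
\item[(U1)] Let $\theta$ be irreducible and unitary and let $\pi$ be irreducible and Hermitian.
The induced form on $\theta \rtimes \pi$ is nondegenerate, and it is definite if and only if
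$\pi$ is unitary.
\item[(U2)] Suppose that $\sigma_1 \nu^{s_1} \times \cdots \times \sigma_r \nu^{s_r} \rtimes \pi$
is irreducible and Hermitian for all $s$ in a connected subset of $\R^r$. Then it is unitary for
all these $s$ or for none.
\item[(U3)] If it is unitary for all these $s$, then at every point of the closure all its
irreducible subquotients are unitary.
\end{itemize}

The next result will only be needed from Subsection \ref{par:Arthur} on. Part (a) is proven in
\cite{AtMi} and \cite{HJLLZ2}, and part (b) in \cite{Moe1}. They are stated there for
representations of Arthur type, which by \cite{AtMi} amounts to the same.

\begin{thm}\label{thm:small}
Let $\pi_0$ be irreducible, unitary and of good parity.
\enuma{
\item Let $0 < y_i < 1/2$. The representation
$u_{k_1} \nu^{y_1} \times \cdots \times u_{k_r} \nu^{y_r} \rtimes \pi_0$ is unitary if and only if
$u_k \rtimes \pi_0$ is irreducible for every shape $k$ which occurs an odd number of times among
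the $k_i$.
\item If the cuspidal support of each $u_{k_i}$ has bad parity, then
$u_{k_1} \times \cdots \times u_{k_r} \rtimes \pi_0$ is irreducible.
}
\end{thm}

\section{Laurent expansions}
\label{sec:Laurent}

\subsection{A cluster of Speh representations} \

In this section and the next we fix a line $\ell = (\rho,x)$, and we identify shapes with
points of $V = \Z_{\geq 1}^2 \subset \Z^2$. A point $(a,b)$ is even or odd according to the
parity of $a+b$. We write $X_k = X_{k,x}$ and
\[
X'_k = X'_{k,x} = \begin{cases} u_k \nu^{x-1} & \text{if $k$ is even,}\\
u_k \nu^{x + 1/2} & \text{if $k$ is odd.} \end{cases}
\]
For $k \in \Z^2 \setminus V$ we put $X_k = 1$. For a finitely supported $m : V \to \Z$ we write
$X^m = \prod_k X_k^{m_k}$.

We orient the edges of the square grid on $\Z^2$: horizontal edges point away from their even
end and vertical edges point away from their odd end. Then every unit square is an oriented
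cycle. By (S2)
\begin{equation}\label{eq:exchange}
X_k X'_k = \prod_{l \to k} X_l + \prod_{k \to l} X_l = (1 + \hat y_k) \prod_{k \to l} X_l ,
\qquad \hat y_k := \prod_{l \to k} X_l \Big/ \prod_{k \to l} X_l .
\end{equation}

\begin{lem}\label{lem:cluster}
Let $\mathcal X$ be $\{X_l : l \in V\}$, or the set obtained from it by replacing one $X_k$
with $X'_k$. All products of elements of $\mathcal X$ are irreducible. The multisegments of
the elements of $\mathcal X$ form a basis of the free abelian group on the segments in
$\rho \nu^{x+\Z}$. In particular $\mathcal X$ is algebraically independent.
\end{lem}
\begin{proof}
Two different members of $\mathcal X$ have different shapes, and their exponents differ by at
most $1$. So (S1) gives the first claim.

Fix $a$. The multisegment of $X_{(a,b)}$ consists of $b$ consecutive segments of length $a$.
When $b$ increases by one, one segment is added, alternately on the left and on the right. This
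proves the second claim for $\{X_l\}$. The multisegments of $X_{(a,b)}$ and $X'_{(a,b)}$ have
the same sum as those of $X_{(a,b+1)}$ and $X_{(a,b-1)}$, which proves it in the other cases.
Thus different monomials in $\mathcal X$ are different irreducible representations.
\end{proof}

We need some results on products with a \emph{real} representation, that is, an $X \in \Irr_\ell$
such that $X \times X$ is irreducible. By \cite{BuKu,BrKl} the ring $R_\ell$ with its basis
$\Irr_\ell$ is the ungraded Grothendieck ring of the quiver Hecke algebras of type $A_\infty$.
So we may use the integers $\Lambda (\sigma,\tau)$, the degrees of the R-matrices, from
\cite{KKKO2}. Let $X,\tau,\tau' \in \Irr_\ell$ with $X$ real. The following is shown in
\cite[\S 3]{KKKO1} and \cite[\S 3.1, \S 3.2, \S 4.1]{KKKO2}.
\begin{itemize}
\item[(K1)] The number $\dd (X,\tau) = \frac12 (\Lambda (X,\tau) + \Lambda (\tau,X))$ lies in
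$\Z_{\geq 0}$. It vanishes if and only if $X \times \tau$ is irreducible. Then we say that $X$
and $\tau$ commute.
\item[(K2)] Every constituent $\sigma$ of $\tau \times \tau'$ satisfies
$\Lambda (X,\sigma) \leq \Lambda (X,\tau) + \Lambda (X,\tau')$, with equality if
$\tau \times \tau'$ is irreducible.
\item[(K3)] The head $X \hd \tau$ of the product of $X$ and $\tau$ is irreducible and has
multiplicity one. We have $\Lambda (X, X \hd \tau) = \Lambda (X,\tau)$, and $\Lambda (X,\cdot)$ is
smaller on all other constituents. The map $\tau \mapsto X \hd \tau$ is injective. If $Y$ is real
and commutes with $X$, then $\Lambda (Y, X \hd \tau) = \Lambda (Y,X) + \Lambda (Y,\tau)$.
\item[(K4)] The analogues of (K2) and (K3) hold with the arguments of $\Lambda$ interchanged and
with $\tau \hd X$ instead of $X \hd \tau$. If $\dd (X,\tau) > 0$, then
$X \hd \tau \neq \tau \hd X$.
\end{itemize}
Consequently, if $\dd (X,\tau) > 0$, then $\dd (X,\sigma) < \dd (X,\tau)$ for all constituents
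$\sigma$ of $X \times \tau$. By (S1) a supercuspidal representation commutes with almost all
$X_l$. By (K2) and (K4) so does every $\tau \in \Irr_\ell$.

\begin{prop}\label{prop:Laurent}
Let $\tau \in \Irr_\ell$ and $k \in V$.
\enuma{
\item $\tau$ is a Laurent polynomial in the $X_l$, with nonnegative integer coefficients.
\item For $d > 0$, the coefficient of $X_k^{-d}$ in $\tau$ is divisible by $(1 + \hat y_k)^d$.
\item If $N$ is sufficiently large with $N_k = 0$, then every constituent of $X^N \tau$ has the
form $X^m$, or the form $X^m (X'_k)^d$ with $m_k = 0$.
}
\end{prop}
\begin{proof}
Let $\mathcal X$ be as in Lemma \ref{lem:cluster}. Multiply $\tau$ by $X^{\dd (X,\tau)}$ for
each $X \in \mathcal X$. Multiplication by $X$ lowers $\dd (X,\cdot)$ as long as it is positive,
and does not raise $\dd (Y,\cdot)$ for $Y \in \mathcal X$. Hence every constituent $\sigma$ of the
product commutes with all of $\mathcal X$, and $\sigma M$ is irreducible for every monomial $M$ in
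$\mathcal X$. By Lemma \ref{lem:cluster} there are monomials $M,M'$ such that $\sigma M$ and $M'$
have the same multisegment. Then $\sigma M = M'$. The elements of $\mathcal X$ are prime, so
$\sigma$ is a monomial.

This proves (a), and also that $\tau$ is a Laurent polynomial in $X'_k$ and the $X_l$ with
$l \neq k$. Comparing the two expansions by means of \eqref{eq:exchange} we get (b). Thus $\tau$
lies in $\Z [X_l^{\pm 1} : l \neq k][X_k,X'_k]$. So $X^N \tau$ is a linear combination of the
elements listed in (c), and these are irreducible.
\end{proof}

\subsection{Extreme terms} \

All terms of $\tau \in \Irr_\ell$ have the same cuspidal support, where we extend that notion
additively to Laurent monomials. Modulo the $\hat y_k$, every Laurent monomial can be written in
the variables $X_{(a,1)}$, whose cuspidal supports are linearly independent. Hence two Laurent
monomials with the same cuspidal support differ by a factor $\hat y^h = \prod_k \hat y_k^{h_k}$.

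By (K1) and (K2), $\Lambda$ extends to an antisymmetric bilinear form on the group of Laurent
monomials. We consider $\deg_k := \Lambda (X_k,\cdot)$ as a grading on Laurent polynomials.

\begin{lem}\label{lem:grading}
\enuma{
\item If $\sigma \in \Irr_\ell$ commutes with $X_k$, then it is homogeneous for $\deg_k$, of
degree $\Lambda (X_k,\sigma)$.
\item There is a $c \neq 0$ such that $\deg_k (\hat y_l) = c \, \delta_{kl}$ for all $k,l \in V$.
}
\end{lem}
\begin{proof}
(a) Let $X^m$ be a constituent of $X^N \sigma$. The upper bounds for $\Lambda (X_k,X^m)$ and
$\Lambda (X^m,X_k)$ from (K2) and (K4) add up to zero. By (K1) both are attained.

(b) For $l \neq k$ the representation $X'_l$ commutes with $X_k$, so $\deg_k (\hat y_l) = 0$ by (a).
By (K3) the two terms of $X_k X'_k$ have different degrees, so $c_k := \deg_k (\hat y_k)$ is nonzero.
If $k \to l$, then $\Lambda (\hat y_k,\hat y_l) = -c_l$ and $\Lambda (\hat y_l,\hat y_k) = c_k$.
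Hence $c_k = c_l$.
\end{proof}

Once we fix one Laurent monomial $X^g$ with a given cuspidal support, all others can be written
uniquely as $X^g \hat y^h$. We call $h_k$ the \emph{height} at $k$. For $\Gamma \subset V$ let
$\tau_\Gamma$ be the sum of those terms of $\tau$ whose height at $l$ is minimal among all terms of
$\tau$, for every $l \in V \setminus \Gamma$.

\begin{prop}\label{prop:faces}
Let $\tau \in \Irr_\ell$.
\enuma{
\item $X^N \tau_\Gamma$ is irreducible for all sufficiently large $N$ supported outside $\Gamma$.
\item $\tau_\emptyset$ is a single Laurent monomial, and it determines $\tau$.
}
The same holds with maximal instead of minimal heights.
\end{prop}
\begin{proof}
By Lemma \ref{lem:grading}.b and (K4) it suffices to treat the terms on which the $\deg_l$ are maximal.
For large $n$ all constituents of $X_l^n \tau$ commute with $X_l$, so they are homogeneous for $\deg_l$.
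By (K3) exactly one has the largest degree $\Lambda (X_l,\tau)$, namely
$\tau' = X_l \hd ( \cdots (X_l \hd \tau))$. Thus the maximum of $\deg_l$ on $\tau$ is
$\Lambda (X_l,\tau)$, and the part of $\tau$ in that degree is $X_l^{-n} \tau'$.

For every $j \in V$ we have $\Lambda (X_j,\tau') = n \deg_j (X_l) + \Lambda (X_j,\tau)$ by (K3). So the
maximum of $\deg_j$ on $X_l^{-n} \tau'$ is the same as on $\tau$. We repeat this for the finitely many
$l \notin \Gamma$ with $\dd (X_l,\tau) > 0$. The outcome is an irreducible representation which
commutes with all $X_l$ for $l \notin \Gamma$. It is a monomial in these variables times the required
part of $\tau$, which proves (a).

For $\Gamma = \emptyset$ the outcome is a monomial, by the proof of Proposition \ref{prop:Laurent}.
Given two representations, we can use the same sequence of operations $X_l \hd$ for both. These
operations are injective, so (b) follows.
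\end{proof}

\section{Domino representations}
\label{sec:domino}

\subsection{Tilings} \
\label{par:tilings}

Let $\Gamma \subset V$ be finite. A \emph{cell} of $\Gamma$ is a unit square together with a maximal
nonempty set of consecutive corners that lie in $\Gamma$. The \emph{edges of the cell} are the sides
of the square which meet that set. Thus every unit square that meets $\Gamma$ gives one cell, except
that it gives two when it meets $\Gamma$ in just two opposite corners.

A \emph{tiling} of $\Gamma$ is a function $t$ from the edges that meet $\Gamma$ to $\{0,1\}$, such
that every cell has exactly one edge with $t = 1$. Such an edge is the middle edge of a domino, which
covers the two cells that it belongs to. For $k \in \Z^2$ let $t(k)$ be the sum of $t$ over the edges
at $k$ on which it is defined.

For $k \in \Gamma$, two perpendicular edges at $k$ belong to a common cell. So $t(k) \leq 2$, with
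equality if and only if $t = 1$ on both incoming edges or on both outgoing edges. In that case we can
\emph{flip} at $k$, by exchanging these two pairs. For a function $h : \Z^2 \to \Z$ supported on
$\Gamma$ we put $dh (k \to l) = h_k - h_l$. The flip which replaces the incoming edges by the outgoing
edges adds $d 1_{\{k\}}$ to $t$. We call it upward. The edges of a cell form an oriented cycle, or an
oriented path with both ends outside $\Gamma$, so $dh$ sums to zero over each cell.

A \emph{class} for $\Gamma$ is an equivalence class $C$ of tilings under flips, such that every
$k \in \Gamma$ can be flipped in some element of $C$. For $\Gamma = \emptyset$ there is one class,
with one element. Parts (a) and (b) of the next lemma are of a well-known kind, see \cite{Pro}.

\begin{lem}\label{lem:lattice}
Let $C$ be a class for $\Gamma$ and $t_0 \in C$. Let $H$ be the set of all $h : \Z^2 \to \Z$ supported
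on $\Gamma$ with $t_0 + dh \geq 0$.
\enuma{
\item $H$ is closed under pointwise minima and maxima. If $h \leq h'$ in $H$, then $t_0 + dh'$ is
obtained from $t_0 + dh$ by upward flips.
\item The map $h \mapsto t_0 + dh$ is a bijection $H \to C$.
\item Let $C'$ be the set of tilings obtained from $t_0$ by flips in some subset of $\Gamma$, and let
$\Gamma'$ be the set of vertices that actually get flipped. Restriction to the edges that meet
$\Gamma'$ identifies $C'$ with a class for $\Gamma'$.
}
\end{lem}
\begin{proof}
(a) The first claim is clear from the inequalities, and every $t = t_0 + dh$ with $h \in H$ is a tiling.
Suppose that $h \leq h'$ and $h \neq h'$, and let $D \subset \Gamma$ be the set where $h' - h$ is maximal.
Since $t + d(h'-h) \geq 0$, we have $t = 1$ on all edges that enter $D$.

If every vertex of $D$ had an incoming edge with $t = 0$, then $D$ would contain an oriented cycle on
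which $t$ vanishes. The sum over an oriented cycle is the same for $t$ and for all elements of $C$. So no
vertex on this cycle could ever be flipped, contrary to the definition of a class. Hence an upward flip
is possible in $D$, and we conclude by induction.

(b) The map is injective because $\Gamma$ is finite, and its image contains $C$. By (a) every $h \in H$
is connected to $0$ via $\min (h,0)$.

(c) The edges of a cell of $\Gamma'$ are among the edges of one cell of $\Gamma$. So the sum of a tiling
over them is at most $1$. This sum is constant on $C'$, and it equals $1$ at a flip of one of the corners
of the cell.
\end{proof}

A \emph{domino datum} is a triple $(\Gamma,C,n)$, where $C$ is a class for $\Gamma$ and $n : V \to \Z$
has finite support, with
\begin{equation}\label{eq:n}
n_k = 1 \text{ for } k \in \Gamma, \qquad n_k \geq t(k) \text{ for } k \in V \setminus \Gamma
\text{ and } t \in C .
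\end{equation}
We put $m_k (t) = n_k - t(k)$ and
\[
Z(\Gamma,C,n) = \sum\nolimits_{t \in C} X^{m(t)} .
\]
All exponents are at least $-1$, and $m_k (t) = -1$ if and only if $k \in \Gamma$ and $t$ can be flipped
at $k$. An upward flip at $k$ multiplies $X^{m(t)}$ by $\hat y_k$. So the functions $h$ in Lemma
\ref{lem:lattice} are the heights of the terms, and all terms are different.

The datum can be recovered from $Z(\Gamma,C,n)$. Indeed $\Gamma$ is the set of variables with a pole,
and $t_0$ is determined by $H$ because $t_0 + dh$ takes both values $0$ and $1$ on every edge.

\subsection{Irreducibility} \

\begin{thm}\label{thm:irr}
For every domino datum, $Z = Z(\Gamma,C,n)$ belongs to $\Irr_\ell$.
\end{thm}
\begin{proof}
For $k \in \Gamma$ the terms of $Z$ with a pole in $X_k$ are paired by the flip at $k$. By
\eqref{eq:exchange}, $Z$ lies in $R_\ell [X_l^{-1} : l \neq k]$. Therefore the element
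$Z \prod_{k \in \Gamma} X_k$ of $R_\ell$ is divisible by each of the distinct primes $X_k$ with
$k \in \Gamma$, and $Z \in R_\ell$.

We use induction on $|\Gamma|$. For $\Gamma = \emptyset$ we have Lemma \ref{lem:cluster}. Otherwise
choose $k \in \Gamma$ with a neighbour outside $\Gamma$. The edge to this neighbour shows that the height
at $k$ takes exactly two consecutive values on $C$, say $0$ and $1$. Write $C = C_0 \sqcup C_1$ and
$Z = Z_0 + Z_1$ accordingly. By Lemma \ref{lem:lattice}.a each $C_i$ is connected by flips in
$\Gamma \setminus \{k\}$. By Lemma \ref{lem:lattice}.c and the induction hypothesis, $X_k^N Z_0$ and
$X_k^N Z_1$ are irreducible for all $N \geq 1$.

Write $Z = \sum_j a_j \tau_j$ with distinct $\tau_j \in \Irr_\ell$ and $a_j \neq 0$. All $\tau_j$ have
the same cuspidal support as the terms of $Z$. Let $\mu$ be the least height at $k$ which occurs in any
of them. By Proposition \ref{prop:faces}, the nonzero parts of height $\mu$ of the $\tau_j$ become distinct
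irreducible representations after multiplication by a large power of $X_k$. In particular they cannot
cancel, so $\mu = 0$. As $X_k^N Z_0$ is irreducible, exactly one $\tau_j$ attains the height $0$. Call it
$\tau$. Its coefficient is $1$ and its part of height $0$ is $Z_0$.

In the same way no $\tau_j$ has a term of height larger than $1$, and exactly one, say $\tau'$, attains
the height $1$. So every $\tau_j$ equals $\tau$ or $\tau'$. If $\tau \neq \tau'$, then $\tau = Z_0$. But
$Z_0$ has a pole in $X_k$ and constant height at $k$, which contradicts Proposition \ref{prop:Laurent}.b.
Hence $Z = \tau = \tau'$.
\end{proof}

We call the $Z(\Gamma,C,n)$ \emph{domino representations}.

\begin{rem}
The multisegment of $\tau \in \Irr_\ell$ is easily read off from its Laurent expansion. The constituent of
$X^N \tau$ whose multisegment is the sum of those of $X^N$ and $\tau$ is the only one for which the sum of
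the squares of the lengths of the segments is minimal. So the multisegment of $\tau$ is that of the unique
term $X^m$ which minimizes $\sum_{a,b} a^2 b \, m_{(a,b)}$.
\end{rem}

\subsection{Representations with simple poles} \

\begin{thm}\label{thm:poles}
Let $\tau \in \Irr_\ell$ and suppose that all exponents in its Laurent expansion are at least $-1$. Then
$\tau$ is a domino representation.
\end{thm}
\begin{proof}
Write $\tau_\emptyset = X^g$. By a \emph{partial datum} we mean a triple $(\Gamma,C,n)$ which satisfies
the first condition in \eqref{eq:n} but not necessarily the second, and whose lowest tiling $t_0$ has
$m(t_0) = g$. There is one with $\Gamma = \emptyset$.

Consider a partial datum. For large $N$ supported outside $\Gamma$, both $X^N Z(\Gamma,C,n)$ and
$X^N \tau_\Gamma$ are irreducible with lowest term $X^{N+g}$. By Proposition \ref{prop:faces}.b
\begin{equation}\label{eq:face}
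Z(\Gamma,C,n) = \tau_\Gamma .
\end{equation}
If the second condition in \eqref{eq:n} holds, then $Z(\Gamma,C,n) = \tau$ for the same reason. Otherwise
some $k \in V \setminus \Gamma$ has a negative exponent in some term, and by \eqref{eq:face} that exponent
is $-1$. We will construct a partial datum for $\Gamma \cup \{k\}$. This suffices, since by \eqref{eq:face}
$\Gamma$ stays inside the finite set of variables in which $\tau$ has a pole.

We describe $C$ by the set $H$ of Lemma \ref{lem:lattice}, so $h \geq 0$ for all $h \in H$. As every vertex
of $\Gamma$ gets flipped,
\begin{equation}\label{eq:enter}
t_0 = 1 \text{ on every edge that enters } \Gamma \text{ from outside.}
\end{equation}
At the neighbours of $k$ in $\Gamma$ the height takes the values $0$ and $1$. The exponent of $X_k$ is
\begin{equation}\label{eq:mk}
m_k (h) = g_k + \sum\nolimits_{k \to l} h_l - \sum\nolimits_{l \to k} h_l .
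\end{equation}

\emph{Step 1. We have $m_k (h) = -1$ if and only if $h_l = 1$ for all neighbours $l \in \Gamma$ of $k$.}

Suppose that $m_k (h) = -1$, and pass from $h$ to the largest element of $H$ by upward flips. Assume that a
neighbour of $k$ is flipped on the way. Consider the first such flip, say at $l$ and starting from $h'$.
Then $m_k (h') = m_l (h') = -1$. If $l \to k$, the flip produces the exponent $-2$ at $k$, which is excluded
by \eqref{eq:face}. So $k \to l$. The term $X^{m(h')}$ of $\tau$ has minimal height at $k$. By Proposition
\ref{prop:Laurent}.b, $\tau$ also has a term $X^{m(h')} \hat y_k^j$ with $j > 0$. Its exponent at $l$ is at
most $-2$, again a contradiction.

This proves one implication. The other follows from \eqref{eq:mk}, because the value $-1$ does occur.

\emph{Step 2. If $k \to l$ with $l \in \Gamma$, then in both unit squares along this edge all corners except
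$k$ lie in $\Gamma$.}

Let $h$ be the largest element of $H$ with $h_l = 0$. By Step 1 and \eqref{eq:mk}
\[
0 \leq m_k (h) = -1 + |\{ j \in \Gamma : j \to k, h_j = 0 \}| - |\{ j \in \Gamma : k \to j, h_j = 0 \}| .
\]
The last set contains $l$. So both vertices $l'$ with $l' \to k$ lie in $\Gamma$ and have $h_{l'} = 0$. Fix
one of them. We must show that the fourth corner $l + l' - k$ lies in $\Gamma$.

Call an oriented path \emph{free} if it stays in $\Gamma$ and $t_0$ vanishes on it. Let $D$ be the set of
endpoints of free paths starting at $l$, including $l$ itself. By \eqref{eq:enter} and the definition of $D$,
we have $t_0 = 1$ on every edge that enters $\Gamma \setminus D$. So $1_{\Gamma \setminus D}$ lies in $H$.
It vanishes at $l$, hence it is at most $h$, and $l' \in D$.

Suppose that a free path contains three consecutive steps $p \to q \to r \to s$, of which the first and the
third have opposite directions. They are sides of a unit square, so $t_0 = 1$ on the fourth side $s \to p$.
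Let $p \to q' \to r' \to s$ be the remaining sides of the other square along $s \to p$. If $q'$ or $r'$ were
outside $\Gamma$, then the cell given by that square would also have an edge that enters $\Gamma$. By
\eqref{eq:enter} it would have two edges with $t_0 = 1$. Hence $q',r' \in \Gamma$ and the path
$p \to q' \to r' \to s$ is free. In other words, we may interchange the first and the third step.

The steps of an oriented path are alternately horizontal and vertical. We have shown that a free path remains
free when we permute its horizontal steps, or its vertical steps. The first step of a free path from $l$ to
$l'$ is $\pm (l' - k)$, and the total displacement along that axis is $l' - k$. So we can arrange that the
first step is $l' - k$. Then $l + l' - k \in \Gamma$, as required.

\emph{Step 3. The new partial datum.}

We extend $t_0$ to the edges between $k$ and its neighbours outside $\Gamma$, by $1$ on those that point to
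$k$ and by $0$ on the others. Consider a unit square $k \to l \to r \to l' \to k$ and its cell for
$\Gamma \cup \{k\}$ which contains $k$.
\begin{itemize}
\item If $l \in \Gamma$, then by Step 2 this cell has the same edges as a cell of $\Gamma$.
\item If $l \notin \Gamma$ and $l' \in \Gamma$, then it has the edges of a cell of $\Gamma$ and the edge
$k \to l$, on which $t_0 = 0$.
\item If $l,l' \notin \Gamma$, then it has two edges, with values $1$ and $0$.
\end{itemize}
So $t_0$ is a tiling of $\Gamma \cup \{k\}$. We redefine $n$ by $n_j = g_j + t_0 (j)$. At the largest element
of $H$, the tiling equals $1$ on the two incoming edges of $k$ and $0$ on the outgoing edges. Thus $k$ can be
flipped, and $n_k = 1$ by Step 1.

Finally, $t_0$ admits no downward flip in $\Gamma$. A downward flip at $k$ would require $g_k = -1$. By Step 1
$k$ would then have no neighbours in $\Gamma$, and $t_0$ would vanish on its outgoing edges. So that is
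impossible as well, and by Lemma \ref{lem:lattice}.a $t_0$ is the lowest element of its new class.
\end{proof}

\section{Unitary representations}
\label{sec:unit}

\subsection{Two basic families} \

From now on we consider all lines together, so a monomial is a product of variables $X_{k,x}$. Let $\pi_0$
be irreducible, half-integral and Hermitian.

A \emph{small product} is a representation $Y = u_{k_1} \nu^{y_1} \times \cdots \times u_{k_r} \nu^{y_r}$
with $0 < y_i < 1/2$. Let $\odd (Y)$ be the set of shapes that occur an odd number of times in $Y$. We
consider
\begin{equation}\label{eq:basic}
Y \rtimes \pi_0 \qquad \text{and} \qquad u_k \nu^{1-e} \times Y \rtimes \pi_0 ,
\end{equation}
where in the second case $0 < e < 1/2$ and $u_k \nu^e$ is not a factor of $Y$. Up to contragredients,
$X_{k,x}$ is $u_k \nu^{e(k,x)}$ and $X'_{k,x}$ is $u_k \nu^{1 - e(k,x)}$. So \eqref{eq:basic} lists precisely
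the representations $X^m \rtimes \pi_0$, and $X'_{k,x} X^m \rtimes \pi_0$ with $m_{k,x} = 0$. They are
irreducible and Hermitian by Lemma \ref{lem:cluster} and Proposition \ref{prop:Jantzen}.

In the second case let $j \in \Z / 2\Z$ be the number of factors $u_k \nu^y$ of $Y$ with $y > e$. With
$A = \odd (Y)$, we say that the representations \eqref{eq:basic} have \emph{type} $P(A)$ and $P(k,A,j)$
respectively.

\begin{lem}\label{lem:type}
The unitarity of the representations \eqref{eq:basic} depends only on $\pi_0$ and their type.
\end{lem}
\begin{proof}
By (U2) we may move $e$ and the $y_i$ in $(0,1/2)$, as long as no factor of shape $k$ meets the exponent $e$.
When two factors both equal $u_l \nu^y$, we may replace them by the unitary representation
$u_l \nu^y \times u_l \nu^{-y}$, and then omit them by (U1). In the end there is at most one factor of each
shape, except that in the second case there can be one of shape $k$ on each side of $e$. Which factors
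remain is determined by the type, and the set of possible exponents is connected.
\end{proof}

So we may speak of unitary types. Let $N_+ (k)$ and $N_- (k)$ be the sets of horizontal and vertical neighbours
of $k$ in $V$, regarded as shapes with the same $\rho$. With $\sd$ denoting the symmetric difference, we put
\[
A_\pm = A \sd \{k\} \sd N_\pm (k) .
\]

\begin{lem}\label{lem:wall}
The types $P(k,A,0)$ and $P(k,A,1)$ are not both unitary. If $P(A_+)$ and $P(A_-)$ are unitary, then one of
$P(k,A,0)$ and $P(k,A,1)$ is unitary.
\end{lem}
\begin{proof}
Fix $x$ and a monomial $X^m$ without factors on the line $(\rho,x)$, such that $\odd (X^m) = A \sd \{k\}$.
Consider
\[
I_s = X_{k,x} \nu^s \times X'_{k,x} \times X^m \rtimes \pi_0 .
\]
For small $s \neq 0$ this has type $P(k,A,0)$ or $P(k,A,1)$, depending on the sign of $s$. By
\eqref{eq:exchange} $I_0$ has two constituents, of types $P(A_+)$ and $P(A_-)$.

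The Hermitian forms on the $I_s$ come from the intertwining operator which negates the exponents of all the
Speh factors. It is a product of operators of rank one. Each of these involves either two Speh factors (possibly
replaced by their contragredients), or one Speh factor and $\pi_0$. We multiply each of them by a power of $s$,
so that it is holomorphic and nonzero at $s = 0$. We may start the product with the operator induced by
\[
J(s) : X_{k,x} \nu^s \times X'_{k,x} \to X'_{k,x} \times X_{k,x} \nu^s .
\]
At $s = 0$ all the other operators are induced from maps between irreducible representations, by (S1) and
Proposition \ref{prop:Jantzen}. So they are invertible there. Hence the Jantzen filtration of $I_0$ has the
same levels as that defined by $J(s)$.

Recall from \cite[\S 3]{Vog} that the layers of a Jantzen filtration carry nondegenerate Hermitian forms. On
one side of $0$ the signature is the sum of their signatures, and on the other side the odd layers change sign.
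Up to a twist, $J(s)$ defines the Hermitian forms on $u_k \nu^{t} \times u_k \nu^{-t}$ for $t$ near $\pm 1/2$.
By (S3) these are definite on exactly one side. Therefore the levels of the two constituents differ by an odd
number. Applied to $I_s$, this gives both claims.
\end{proof}

\begin{lem}\label{lem:double}
For $d \geq 2$ and $m_{k,x} = 0$, the representation $(X'_{k,x})^d X^m \rtimes \pi_0$ is not unitary.
\end{lem}
\begin{proof}
Suppose that it is. By (U2), $X'_{k,x_1} \cdots X'_{k,x_d} X^m \rtimes \pi_0$ is unitary for
$x_1 < \cdots < x_d$ close to $x$. Fix $i$ and induce with the unitary representation
$\prod_{r \neq i} X_{k,x_r} \times X_{k,x_r}^\vee$. By \eqref{eq:exchange} one of the constituents is
\[
X'_{k,x_i} X^m \prod_{r \neq i} \Big( X_{k,x_r} \prod_{l \in N_+ (k)} X_{l,x_r} \Big) \rtimes \pi_0 ,
\]
and it is unitary by (U1). For $i = 1$ and $i = 2$ these representations have types $P(k,A,j)$ with the same $A$
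and different $j$. This contradicts Lemma \ref{lem:wall}.
\end{proof}

\subsection{Reduction to tilings} \

Suppose that $\tau = \prod_\ell \tau_\ell$ with $\tau_\ell = Z(\Gamma_\ell,C_\ell,n_\ell)$. The terms
$X^{m(\bt)}$ of $\tau$ are indexed by $\bt \in \prod_\ell C_\ell$, and that set is connected by flips. To $\bt$
we attach the type $P(A)$, where $A$ is the set of shapes $k$ for which $\sum_x m_{k,x}(\bt)$ is odd.

If $\bt$ and $\bt'$ differ by a flip at $k$ on the line $(\rho,x)$, then
\begin{equation}\label{eq:flip}
X^{m(\bt)} + X^{m(\bt')} = X'_{k,x} X^{m'}
\end{equation}
for a Laurent monomial $X^{m'}$ with $m'_{k,x} = 0$. We attach to this flip the type $P(k,A,j)$ of
$X'_{k,x} X^{m' + 2N} \rtimes \pi_0$, for large $N$ with $N_{k,x} = 0$. Then $\bt$ and $\bt'$ have the types
$P(A_\pm)$, and
\begin{equation}\label{eq:j}
j = \sum\nolimits_{x' \,:\, e(k,x') > e(k,x)} m_{k,x'}(\bt) \mod 2 .
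\end{equation}

\begin{thm}\label{thm:red}
The representation $\pi = (\prod_\ell \tau_\ell) \rtimes \pi_0$ is unitary if and only if the following three
conditions hold:
\begin{itemize}
\item[(i)] $\pi_0$ is Hermitian;
\item[(ii)] every $\tau_\ell$ is a domino representation;
\item[(iii)] the types attached to all $\bt \in \prod_\ell C_\ell$ and to all flips are unitary.
\end{itemize}
\end{thm}
\begin{proof}
We may assume (i). For a monomial $U$, the representation $U \times U^\vee$ is irreducible and unitary by (S1)
and (S3). Put
\[
I_U (\pi) = U \times U^\vee \rtimes \pi ,
\]
with the induced Hermitian form. By Proposition \ref{prop:Jantzen} its constituents are the
$\sigma \rtimes \pi_0$, where $\sigma$ runs through the constituents of $U^2 \tau$.

Suppose that $\pi$ is unitary. Then so are all these constituents. Fix $(k,x)$ and take $U = X^N$, with $N$ large
and $N_{k,x} = 0$. By Proposition \ref{prop:Laurent} every $\sigma$ is a monomial or has the form
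$(X'_{k,x})^d X^m$ with $m_{k,x} = 0$. By Lemma \ref{lem:double} $d \leq 1$. So $X_{k,x}$ occurs in $\tau$ only
with exponents at least $-1$, and Theorem \ref{thm:poles} gives (ii). The type of every flip at $(k,x)$ occurs
among the constituents of $I_U (\pi)$. When also $N_{k,x}$ is large, the type of every $\bt$ occurs. This proves
(iii).

Conversely, assume (ii) and (iii). We start with a general observation. Let $I$ carry a nondegenerate invariant
Hermitian form, and suppose that its constituents are Hermitian and pairwise inequivalent. Then $I$ is their
orthogonal direct sum. Indeed, an isotropic irreducible subrepresentation $S$ would occur both in $S^\perp$ and
as $I / S^\perp$.

For large $U$ this applies to $I_U (\pi)$, whose constituents are the $U^2 X^{m(\bt)} \rtimes \pi_0$. By (iii)
the form is definite on each of them, say with sign $\epsilon (\bt)$.

Let $\bt$ and $\bt'$ differ by a flip at $(k,x)$. Write $U = U_1 U_2$, where $U_2$ is a power of $X_{k,x}$ and
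$U_1$ does not involve $X_{k,x}$. Induction in stages gives an isometry
$I_U (\pi) \cong I_{U_2} (I_{U_1} (\pi))$. The observation also applies to $I_{U_1}(\pi)$, so in the notation of
\eqref{eq:flip} it has an orthogonal summand
\[
B = X'_{k,x} X^{m'} U_1^2 \rtimes \pi_0 .
\]
By (iii) the form on $B$ is definite. Then so is the form on $I_{U_2}(B)$, which is the sum of the summands of
$I_U (\pi)$ for $\bt$ and $\bt'$. Hence $\epsilon (\bt) = \epsilon (\bt')$. As $\prod_\ell C_\ell$ is connected by
flips, the form on $I_U (\pi)$ is definite. By (U1) $\pi$ is unitary.
\end{proof}

\subsection{Complementary series over representations of Arthur type} \
\label{par:Arthur}

\begin{thm}\label{thm:main}
Let $\pi_0$ be irreducible, unitary and of good parity. Then $(\prod_\ell \tau_\ell) \rtimes \pi_0$ is unitary if
and only if every $\tau_\ell$ is a domino representation $Z(\Gamma_\ell,C_\ell,n_\ell)$ and, for all
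$\bt \in \prod_\ell C_\ell$:
\begin{itemize}
\item[(V)] $\sum_x m_{k,x}(\bt)$ is even whenever $u_k \rtimes \pi_0$ is reducible;
\item[(E)] for $k \in \Gamma_{(\rho,x)}$, the sum \eqref{eq:j} is odd if and only if
$u_k \nu^{1/2} \rtimes \pi_0$ is reducible.
\end{itemize}
\end{thm}
\begin{proof}
Let $\mathcal I$ be the set of shapes $l$ for which $u_l \rtimes \pi_0$ is irreducible. By Theorem
\ref{thm:small}.a the type $P(A)$ is unitary if and only if $A \subset \mathcal I$. So (V) says that the types of
all $\bt$ are unitary, and we may assume this.

Consider a flip of type $P(k,A,j)$. Both $A_+$ and $A_-$ lie in $\mathcal I$, hence so do
\[
N_+ (k) \cup N_- (k) = A_+ \sd A_- \qquad \text{and} \qquad A \sd \{k\} = A_+ \sd N_+ (k) .
\]
By Lemma \ref{lem:wall} exactly one of the types $P(k,A,0)$ and $P(k,A,1)$ is unitary. In view of Theorem
\ref{thm:red} it remains to show:
\begin{equation}\label{eq:claim}
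P(k,A,0) \text{ is unitary} \iff u_k \nu^{1/2} \rtimes \pi_0 \text{ is irreducible.}
\end{equation}
Fix $e \in (0,1/2)$ and a small product $Y$ with $\odd (Y) = A$, all of whose exponents are smaller than $e$. Put
\[
B_s = u_k \nu^s \times Y \rtimes \pi_0 , \qquad 0 < s \leq 1 - e .
\]
This is irreducible for $s \neq 1/2$, and $B_{1-e}$ has type $P(k,A,0)$. For $s < 1/2$ it has type
$P(A \sd \{k\})$, so then it is unitary.

If $u_k \nu^{1/2} \rtimes \pi_0$ is irreducible, then so is $B_{1/2}$, by Proposition \ref{prop:Jantzen}. In that
case $B_{1-e}$ is unitary by (U2).

Suppose now that $u_k \nu^{1/2} \rtimes \pi_0$ is reducible. Put $M_\pm = \prod_{l \in N_\pm (k)} u_l$. We claim
that $M_\pm \rtimes \pi_0$ is irreducible. This is clear if $M_\pm$ has one factor. Two factors $u_l, u_{l'}$ have
the same parity, and if that is bad we use Theorem \ref{thm:small}.b. If it is good, then
$\pi_1 = u_{l'} \rtimes \pi_0$ is irreducible, unitary and of good parity. For $0 < y < 1/2$ the representation
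\[
u_l \nu^y \rtimes \pi_1 \cong u_{l'} \rtimes (u_l \nu^y \rtimes \pi_0)
\]
is unitary because $l \in \mathcal I$. So $u_l \rtimes \pi_1$ is irreducible by Theorem \ref{thm:small}.a, proving
the claim.

By (S2) it follows that $u_k \nu^{1/2} \times u_k \nu^{1/2} \rtimes \pi_0$ has length two. Let $\sigma$ be a
constituent of the reducible representation $u_k \nu^{1/2} \rtimes \pi_0$. Then
\begin{equation}\label{eq:sigma}
u_k \nu^{1/2} \rtimes \sigma \cong M \rtimes \pi_0 \text{ is irreducible, for some } M \in \{M_+, M_-\} .
\end{equation}
By (U3) the constituent $Y \rtimes \sigma$ of $B_{1/2}$ is unitary. In particular $\sigma$ is Hermitian, and we can
apply Lemmas \ref{lem:type} and \ref{lem:wall} with $\sigma$ in the role of $\pi_0$.

Take $0 < y < e$ and consider $u_k \nu^s \times u_k \nu^y \times Y \rtimes \sigma$. For $0 < s < 1/2$ it has the same
type as $Y \rtimes \sigma$, so it is unitary. By \eqref{eq:sigma} it is irreducible for all $s \in (0,1-e]$. Hence
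the type $P(k, A \sd \{k\}, 0)$ is unitary over $\sigma$.

Assume that $B_{1-e}$ is unitary. By (U1) and \eqref{eq:sigma}, so is
\[
M \rtimes B_{1-e} \cong u_k \nu^{1-e} \times Y \times u_k \nu^{1/2} \rtimes \sigma .
\]
This representation is irreducible, and it remains so when we lower the exponent $1/2$ slightly. By (U2) the type
$P(k, A \sd \{k\}, 1)$ is unitary over $\sigma$. That contradicts Lemma \ref{lem:wall}. So $B_{1-e}$ is not unitary,
which proves \eqref{eq:claim}.
\end{proof}

\begin{rem}\label{rem:local}
A flip at $l$ changes the parity of the exponents precisely at the neighbours of $l$ on the same line. Hence (V) and
(E) hold for all $\bt$ if and only if they hold for one $\bt$ and moreover:
\begin{itemize}
\item $u_k \rtimes \pi_0$ is irreducible for every shape $k$ adjacent to a vertex of some $\Gamma_\ell$;
\item for $x < x'$, no even vertex of $\Gamma_{(\rho,x)}$ is adjacent to a vertex of $\Gamma_{(\rho,x')}$.
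\end{itemize}
\end{rem}

\begin{cor}\label{cor:bad}
Suppose that $\pi_0 = \tau' \rtimes \pi_1$ is irreducible, where $\pi_1$ is unitary and of good parity and the
cuspidal support of $\tau'$ has bad parity. Then $(\prod_\ell \tau_\ell) \rtimes \pi_0$ is unitary if and only if
\[
\Big( \prod\nolimits_\ell \tau_\ell \Big) \times \tau' \nu^s \rtimes \pi_1
\]
satisfies the conditions of Theorem \ref{thm:main} for small $s > 0$. In particular this applies to every
half-integral $\pi_0$ of Arthur type.
\end{cor}
\begin{proof}
For each $\rho$, the part of $\tau' \nu^s$ which is supported on twists of $\rho$, or its contragredient, lies on a
line that differs from those of the $\tau_\ell$. So for small $s \geq 0$ we have a family of irreducible Hermitian
representations, and (U2) applies. Half-integral representations of Arthur type have the required form by \cite{Moe1}.
\end{proof}

\section{Examples}
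\label{sec:exa}

We fix $\rho$ and omit it from the shapes.

\begin{ex}[Interlacing] \

Let $\pi_0$ be unitary and of good parity, with $u_k \nu^{1/2} \rtimes \pi_0$ irreducible. Suppose that the cuspidal
support of $u_k$ has good parity. Consider the product of the $u_k \nu^{\alpha_i}$ and the $u_k \nu^{\beta_j}$, induced
with $\pi_0$, where
\[
0 < \alpha_i < \tfrac12 < \beta_1 < \cdots < \beta_r < 1 \quad \text{and} \quad \alpha_i + \beta_j \neq 1 .
\]
Each $\beta_j$ gives a line with $\Gamma = \{k\}$, on which $m_k = -1$. The neighbours of $k$ have bad parity, so they
impose no conditions. Condition (V) says that the total number of factors is even if $u_k \rtimes \pi_0$ is reducible.
Condition (E) says that the interval $(1 - \beta_1, 1/2)$ contains an even number of the $\alpha_i$, and that each
interval $(1 - \beta_{j+1}, 1 - \beta_j)$ contains an odd number. These are the conditions of \cite{Bar,LMT,MuTa}.
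\end{ex}

\begin{ex}[Every domino representation occurs] \
\label{ex:all}

Let $\pi_0$ be supercuspidal, and let $\alpha \geq 0$ be such that $\rho \nu^\alpha \rtimes \pi_0$ is reducible. By
\cite{Moe2}, $\alpha$ can be arbitrarily large. By \cite{LaTa} the representations $u_k \rtimes \pi_0$ and
$u_k \nu^{1/2} \rtimes \pi_0$ are irreducible when all their exponents are smaller than $\alpha$ in absolute value.
So for every domino representation $\tau \in \Irr_{(\rho,x)}$, the representation $\tau \rtimes \pi_0$ is unitary once
$\alpha$ is large enough.
\end{ex}

\begin{ex}[A region in corank three] \

For $\Gamma = \{(1,1), (2,1), (1,2)\}$ the board is a $3 \times 3$ square with one corner removed. It has four tilings.
From $X_{11} \times \rho \nu^{1+x} = X'_{21} + X'_{12}$ we get
\[
\rho \nu^{1+x} = \frac{X_{31}}{X_{21}} + \frac{X_{22}}{X_{11} X_{21}} + \frac{X_{22}}{X_{11} X_{12}} +
\frac{X_{13}}{X_{12}} .
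\]
Let $\pi_0$ be supercuspidal with $\alpha \geq 3/2$. For distinct $x,x',y \in (0,1/2)$ consider
\[
\rho \nu^{1+x} \times \rho \nu^{1-x'} \times \rho \nu^y \rtimes \pi_0 .
\]
The second factor has $\Gamma = \{(1,1)\}$ on the line $(\rho,x')$, so Remark \ref{rem:local} forces $x < x'$.
Condition (E) for the shape $(1,1)$ requires $y < x'$ on the line $(\rho,x')$ and $y > x$ on the line $(\rho,x)$.
There are no further conditions. Hence the representation is unitary if and only if $x < y < x'$, in agreement with
\cite{Tad4}.
\end{ex}

\begin{ex}[A set $\Gamma$ with a hole] \

A $3 \times 3$ array $\Gamma$ gives the $4 \times 4$ board, whose $36$ tilings form one class. The height at the central
vertex takes three values, on $1$, $34$ and $1$ tilings respectively. The $34$ tilings of middle height form a class for
the ring of eight vertices around the centre. Hence they define a domino representation of their own, and by Example
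\ref{ex:all} a complementary series.
\end{ex}

\begin{thebibliography}{HJLLZ2}

\bibitem[ABPS]{ABPS} A.-M. Aubert, P. Baum, R. Plymen, M. Solleveld,
``Hecke algebras for inner forms of $p$-adic special linear groups'',
J. Inst. Math. Jussieu {\bf 16} (2017).

\bibitem[Ato]{Ato} H. Atobe,
``On the socles of certain parabolically induced representations of $p$-adic classical groups'',
Represent. Theory {\bf 26} (2022).

\bibitem[AtMi]{AtMi} H. Atobe, A. M\'inguez,
``Unitary dual of $p$-adic split $\mathrm{SO}_{2n+1}$ and $\mathrm{Sp}_{2n}$: the good parity case
(and slightly beyond)'', arXiv:2505.09991.

\bibitem[Bar]{Bar} D. Barbasch,
``The unitary spherical spectrum for split classical groups'',
J. Inst. Math. Jussieu {\bf 9} (2010).

\bibitem[BrKl]{BrKl} J. Brundan, A. Kleshchev,
``Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras'',
Invent. Math. {\bf 178} (2009).

\bibitem[BuKu]{BuKu} C.J. Bushnell, P.C. Kutzko,
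\emph{The admissible dual of $\GL(N)$ via compact open subgroups},
Annals of Mathematics Studies {\bf 129}, 1993.

\bibitem[Ciu]{Ciu} D. Ciubotaru,
``Transfer of unitarity to Hecke algebras of Bernstein components'', arXiv:2612.27516.

\bibitem[HJLLZ1]{HJLLZ1} A. Hazeltine, D. Jiang, B. Liu, C.-H. Lo, Q. Zhang,
``On Arthur representations and the unitary dual'', arXiv:2410.11806.

\bibitem[HJLLZ2]{HJLLZ2} A. Hazeltine, D. Jiang, B. Liu, C.-H. Lo, Q. Zhang,
``On the complementary Arthur representations and unitary dual for $p$-adic classical groups'',
preprint, 2025.

\bibitem[HeLe]{HeLe} D. Hernandez, B. Leclerc,
``Cluster algebras and quantum affine algebras'', Duke Math. J. {\bf 154} (2010).

\bibitem[Jan]{Jan} C. Jantzen,
``On supports of induced representations for symplectic and odd-orthogonal groups'',
Amer. J. Math. {\bf 119} (1997).

\bibitem[KKKO1]{KKKO1} S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh,
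``Simplicity of heads and socles of tensor products'', Compos. Math. {\bf 151} (2015).

\bibitem[KKKO2]{KKKO2} S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh,
``Monoidal categorification of cluster algebras'', J. Amer. Math. Soc. {\bf 31} (2018).

\bibitem[KaKi]{KaKi} M. Kashiwara, M. Kim,
``Laurent phenomenon and simple modules of quiver Hecke algebras'',
Compos. Math. {\bf 155} (2019).

\bibitem[LaMi]{LaMi} E. Lapid, A. M\'inguez,
``On a determinantal formula of Tadi\'c'', Amer. J. Math. {\bf 136} (2014).

\bibitem[LMT]{LMT} E. Lapid, G. Mui\'c, M. Tadi\'c,
``On the generic unitary dual of quasisplit classical groups'', Int. Math. Res. Not. (2004).

\bibitem[LaTa]{LaTa} E. Lapid, M. Tadi\'c,
``Some results on reducibility of parabolic induction for classical groups'',
Amer. J. Math. {\bf 142} (2020).

\bibitem[LLW]{LLW} B. Liu, C.-H. Lo, B. Wen,
``On corank 4 unitary representations of classical groups'', arXiv:2603.22255.

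\bibitem[Moe1]{Moe1} C. M{\oe}glin,
``Sur certains paquets d'Arthur et involution d'Aubert--Schneider--Stuhler g\'en\'eralis\'ee'',
Represent. Theory {\bf 10} (2006).

\bibitem[Moe2]{Moe2} C. M{\oe}glin,
``Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de
Langlands'', Contemp. Math. {\bf 614} (2014).

\bibitem[MuTa]{MuTa} G. Mui\'c, M. Tadi\'c,
``Unramified unitary duals for split classical $p$-adic groups; the topology and isolated
representations'', Clay Math. Proc. {\bf 13} (2011).

\bibitem[Pro]{Pro} J. Propp, ``Lattice structure for orientations of graphs'', arXiv:math/0209005.

\bibitem[Spe]{Spe} D. Speyer,
``Perfect matchings and the octahedron recurrence'', J. Algebraic Combin. {\bf 25} (2007).

\bibitem[Tad1]{Tad1} M. Tadi\'c,
``Classification of unitary representations in irreducible representations of general linear group
(non-Archimedean case)'', Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986).

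\bibitem[Tad2]{Tad2} M. Tadi\'c,
``On reducibility and unitarizability for classical $p$-adic groups, some general results'',
Canad. J. Math. {\bf 61} (2009).

\bibitem[Tad3]{Tad3} M. Tadi\'c,
``Irreducibility criterion for representations induced by essentially unitary ones
(case of non-archimedean $\GL(n,\mathcal A)$)'', Glas. Mat. {\bf 49} (2014).

\bibitem[Tad4]{Tad4} M. Tadi\'c,
\emph{Unitarizability in corank three for classical $p$-adic groups},
Mem. Amer. Math. Soc. {\bf 286} (2023).

\bibitem[Vog]{Vog} D. Vogan,
``Unitarizability of certain series of representations'', Ann. of Math. {\bf 120} (1984).

\end{thebibliography}

\end{document}
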